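\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\O{\mathcal{O}}
\def\G{\mathcal{G}}\def\J{\mathcal{J}}\def\V{\mathcal{V}}
\def\W{\mathcal{W}}\def\I{\mathcal{I}}\def\K{\mathcal{K}}
\DeclareMathOperator{\ord}{ord}
\newtheorem*{main}{Main result}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\title[General differential equations]{General algebraic differential equations\\have no entire solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Entire curves, directed manifolds, Pfaff equations, holomorphic foliations}
\subjclass[2020]{32Q45, 32H30, 32S65}

\begin{document}
\begin{abstract}
On any smooth projective variety, a Zariski-general algebraic differential equation with coefficients of large degree has no nonconstant entire solution. For foliations by curves of projective space, this holds in every degree at least two.
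\end{abstract}
\maketitle

Kobayashi's conjecture, proved in large degree by Siu~\cite{Siu15} and Brotbek~\cite{Bro17}, says that one general algebraic equation excludes all entire curves. Demailly~\cite{Dem97} has placed hyperbolicity in the wider setting of directed manifolds, where the curves are subject to differential constraints. One may then ask whether one general \emph{differential} equation excludes all entire curves. Such an equation is usually far from determining its solutions: on a threefold, the local solutions of a Pfaff equation depend on an arbitrary function. We answer the question for equations of every order.

\begin{main}
On every smooth complex projective variety, a general algebraic differential equation of given order and weight, whose coefficients have large enough degree, has no nonconstant entire solution.
\end{main}

Throughout, \textsl{general} means outside a proper Zariski closed subset of the parameter space, and an \textsl{entire curve} is a nonconstant holomorphic map from \(\C\).

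Let \(E_{\ell,w}\) be the Green--Griffiths bundle of jet differentials of order \(\ell\geq1\) and weight \(w\geq1\) on a manifold \(M\) (see~\cite{Dem97}). Its local sections are the polynomials in \(f',\dots,f^{(\ell)}\), with coefficients holomorphic in \(f\), that are homogeneous of weight \(w\) when \(f^{(j)}\) has weight \(j\). In particular \(E_{1,1}=\Omega_M\). We write \(T_f(r)\) for the characteristic function of an entire curve with respect to the given polarization, and \(N^{[k]}\) for the counting function of zeros with multiplicities truncated at \(k\). The main result is a consequence of the following quantitative statement.

\begin{theo}\label{thm:ode}
Let \(M\) be a smooth complex projective variety of dimension \(n\), with a very ample line bundle \(A\). Let \(e\) be the rank of \(E_{\ell,w}\), and let \(t\geq0\) be such that \(E_{\ell,w}\otimes A^t\) is globally generated. For integers \(q\geq2\) and \(d\), set
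\[
k=2qn(n+1)\big(2q(n+e)+1\big),\qquad c=(1-1/q)^2(d-t)-4k^2-kt.
\]
Assume \(c>0\), and let \(P\in H^0(M,E_{\ell,w}\otimes A^d)\) be general. Then every entire curve \(f\colon\C\to M\) satisfies \(P(f)\not\equiv0\) and
\[
N^{[k]}\big(r,P(f)\big)\geq\big(c-o(1)\big)\,T_f(r)
\]
as \(r\to\infty\) outside a set of finite measure.
\end{theo}

With \(q\) of order \(d^{1/5}\), one gets \(c=d-O(d^{4/5})\). This is asymptotically optimal, since the left hand side is at most \((d+o(1))T_f(r)\). For a Pfaff form \(\omega\in H^0(M,\Omega_M\otimes A^d)\), the choice \(q=2\) gives a sufficient degree of order \(n^6\). By Brody's lemma, the directed manifold \((M,\ker\omega)\) is then Kobayashi hyperbolic.

The method also applies to vector fields (Corollary~\ref{coro:field}). On projective space, a different argument gives the optimal range of degrees. Recall that a foliation by curves of degree \(d\) on \(\P^n\) is given by a section \(v\) of \(T_{\P^n}(d-1)\). A holomorphic curve \(f\) is \textsl{tangent} to it if \(f'\wedge v(f)\equiv0\). Such a curve may pass through the zeros of \(v\).

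\begin{theo}\label{thm:fol}
Let \(n\geq2\), \(d\geq2\) and \(0<\varepsilon<1\). A general foliation by curves of degree \(d\) on \(\P^n\) has no tangent entire curve, and each of its invariant irreducible algebraic curves \(C\), of geometric genus \(g\), satisfies
\[
2g-2\geq(d-1-\varepsilon)\deg C.
\]
\end{theo}

The first assertion fails for \(d\leq1\), where the leaves are orbits of linear flows. The second one bounds the degree of an invariant curve in terms of its genus, as in the problems of Poincar\'e and Painlev\'e. For special foliations there is no such bound~\cite{LN02}.

Two questions are left open. We do not expect the degree bound in Theorem~\ref{thm:ode} to be optimal (see Sect.~\ref{sse:degrees}). And we do not exclude algebraic solutions of large genus.
\medskip

Let us compare these statements with earlier work. For foliations of \(\P^n\) of degree at least two, Lins Neto and Soares~\cite{LS96} proved that those with hyperbolic singularities and no invariant algebraic curve contain a dense open set for the Euclidean topology. Brunella~\cite{Bru06} proved that such foliations have no tangent entire curve. His hypothesis on the eigenvalues is not Zariski open, and the point of Theorem~\ref{thm:fol} is to allow all but finitely many resonances. Nondegeneracy of the singularities, which is Zariski open, is known to imply that the leaves are hyperbolic~\cite{LN00}, but this does not exclude entire curves through the singular points. For surfaces, Xie and Zhao~\cite{XZ26} have used the Poincar\'e problem to pass from very general to general hyperbolicity.

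In higher rank, Forstneri\v{c}~\cite{For17} constructed hyperbolic contact structures on \(\C^{2n+1}\) by transcendental means. We know of no published result giving a Zariski open set of hyperbolic Pfaff equations, even on \(\P^3\). The theorems on general hypersurfaces \cite{Siu15,Bro17,BK24,KHC26} do not apply. Indeed, a Pfaff form defines a hypersurface of \(\P(\Omega_M)\) that has degree one on the fibers, and this hypersurface is covered by lines when \(n\geq3\).

The proof of Theorem~\ref{thm:ode} uses a technique of Brotbek and Darondeau~\cite{BD18}, extended to higher jets in~\cite{Bro17} and to the logarithmic case in~\cite{BrD19}. One establishes an ampleness property for a deformation of a Fermat type equation, whose derivatives all involve the same high powers, and one concludes by openness of ampleness. Equations of this kind go back to Masuda and Noguchi~\cite{MN96}. We make two changes. We work with quotients of the bundle of principal parts of a vector bundle, so that the equation may remain linear in the derivatives. And we only use monomials that lie in pencils, so that Nakamaye's theorem can be replaced by a degree computation for binary forms. The second change gives both the polynomial bound and the optimal constant.

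\section{Outline of the proof of Theorem~\ref{thm:ode}}

\subsection{Reduction to a linear equation}
We regard the equation as a section \(F\) of \(E\otimes A^d\), for a vector bundle \(E\). The derivatives of an entire curve \(f\) define a rank one quotient of \(f^*E\), and \(f\) is a solution if \(F\) vanishes in this quotient. By the lemma on the logarithmic derivative, the growth of the quotient is at most a multiple of \(T_f\) that does not depend on \(d\). We show that a general \(F\) cannot vanish in any quotient of such small growth (Theorem~\ref{thm:strong}).

\subsection{The special equation}
Differentiating along \(f\) gives \(k\) linear conditions on the \(k\)-jet of \(F\). All the systems of conditions obtained in this way form a family \(\J\), whose dimension is linear in \(k\). We take for \(F\) a sum of binary forms of degree \(\delta\), with general coefficients, evaluated at pairs of high powers \((\tau^s,\sigma^s)\). By a dimension count, at each point of \(\J\) the terms of \(F\) satisfy few linear relations compared with \(\delta\) (Lemma~\ref{lemm:relations}).

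\subsection{The source of positivity}
Along a curve in \(\J\) on which \(F\) vanishes, one can therefore eliminate all the pencils but one. What remains is almost \(\delta\) independent binary forms vanishing at \([\tau^s:\sigma^s]\). Each contributes about \(s\) times the degree of the curve to the degree of the system of conditions, so the total factor is about \(s\delta\approx d\). This yields an ampleness statement, which passes to the general \(F\) (Proposition~\ref{prop:ample}). Cartan's estimate of Wronskians turns it into an inequality for entire curves.

\section{Entire curves and general sections of vector bundles}

We use the standard facts of Nevanlinna theory~\cite{NW14}. For a holomorphic map \(g\) from \(\C\) to a projective variety and a line bundle \(L\), the characteristic function \(T_{g,L}(r)\) is defined up to \(O(1)\). It is additive and functorial in \(L\), and bounded below if \(L\) is ample or globally generated. Write \(\langle u\rangle_r\) for the mean of \(u\) on the circle of radius \(r\). If sections \(G_\alpha\) generate \(L\) and \(g^*L\) is trivialized, then
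\[
T_{g,L}(r)=\big\langle\log\max_\alpha|G_\alpha(g)|\big\rangle_r+O(1).
\]
All estimates are meant for \(r\to\infty\) outside a set of finite measure. The lemma on the logarithmic derivative states that, for a nonzero meromorphic function \(u\) and \(j\geq1\),
\begin{equation}\label{eq:LLD}
\big\langle\log^+|u^{(j)}/u|\big\rangle_r=o\big(T(r,u)\big)+O(1).
\end{equation}
In this form it also covers rational functions.

In this section \(M\), \(n\) and \(A\) are as in Theorem~\ref{thm:ode}, and \(E\) is a globally generated vector bundle of rank \(e\) on \(M\). We denote by \(\P(E)\) the bundle of its rank one quotients. We fix \(q\geq2\) and set
\[
m=n+e,\qquad p=qn,\qquad\delta=2qm,\qquad R=(n+1)p(\delta+1),\qquad k=2R.
\]
For \(d\geq5k\), we write \(H=H^0(M,E\otimes A^d)\). This is also the space of sections of the line bundle \(L=\O_{\P(E)}(1)\otimes A^d\) on \(\P(E)\).

\begin{theo}\label{thm:strong}
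Let \(d\geq5k\) and let \(F\in H\) be general. Let \(\varphi\colon\C\to\P(E)\) be any holomorphic map whose projection \(f\colon\C\to M\) is nonconstant, and write \(T_\varphi=T_{\varphi,\O(1)}\). Then
\[
\big((1-1/q)^2d-4k^2\big)\,T_f\leq N^{[k]}\big(r,F(\varphi)\big)+k\,T_\varphi+o(T_f+T_\varphi).
\]
If \(F(\varphi)\equiv0\), the inequality holds without the counting term.
\end{theo}

\subsection{Quotients of the bundle of principal parts}
Let \(J^k(E\otimes A^d)\) be the bundle of principal parts of order \(k\), and let \(j^kF\) be its section defined by \(F\in H\). Since \(A\) is very ample and \(E\) is globally generated, the map
\begin{equation}\label{eq:jets}
H^0(M,E\otimes A^b)\longrightarrow J^k(E\otimes A^b)_x
\end{equation}
is surjective for all \(x\in M\) and \(b\geq k\).

Let \(\pi\colon\G\to M\) be the Grassmann bundle of rank \(k\) quotients of \(J^k(E\otimes A^d)\), and let \(\V\) be the universal quotient. We omit \(\pi^*\) from the notation and set
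\[
\W=\V\otimes A^{2k-d}.
\]

\begin{lemm}\label{lemm:nef}
The vector bundle \(\W\) is nef.
\end{lemm}
\begin{proof}
It is a quotient of the pullback of \(J^k(E\otimes A^d)\otimes A^{2k-d}\). This bundle has a filtration with graded pieces \(S^i\Omega_M\otimes E\otimes A^{2k}\), for \(0\leq i\leq k\). They are globally generated, because \(\Omega_M\otimes A^2\) is. Extensions and quotients of nef bundles are nef.
\end{proof}

For a Zariski closed subset \(\J\subset\G\) and \(F\in H\), let \(\J_F\) be the set of points \(y\in\J\) at which the image of \(j^kF\) in \(\V_y\) is zero.

\begin{prop}\label{prop:ample}
Let \(\J\subset\G\) be a Zariski closed subset of dimension at most \(m(k+1)\). For general \(F\in H\), the \(\mathbb{Q}\)-divisor class
\[
\det\W-\big((1-1/q)^2d-2k^2\big)A
\]
is ample on \(\J_F\).
\end{prop}

The proof occupies the next two subsections.

\subsection{Sections built from pencils}
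Choose \(\tau_0,\dots,\tau_n\in H^0(M,A)\) without common zero. Choose also \(\sigma_1,\dots,\sigma_p\in H^0(M,A)\) such that at most \(n\) of them vanish at any point. A \textsl{block} is a pair \(\beta=(i,j)\) with \(0\leq i\leq n\) and \(1\leq j\leq p\). Write
\[
d=s\delta+2(k+1)+b,\qquad k\leq b<k+\delta.
\]
Since \(d\geq5k\) and \(\delta+1\leq k\), we have
\begin{equation}\label{eq:sizes}
s\geq1,\qquad b+2\leq2k,\qquad s\delta\geq d-4k.
\end{equation}
For each block \(\beta=(i,j)\) and each \(0\leq\mu\leq\delta\), take \(a_{\beta,\mu}\in H^0(M,E\otimes A^b)\), and set
\[
z_{\beta,\mu}=\tau_i^{s\mu}\sigma_j^{s(\delta-\mu)},\qquad
g_{\beta,\mu}=a_{\beta,\mu}(\tau_i\sigma_j)^{k+1}z_{\beta,\mu},\qquad
F_0=\sum_{\beta,\mu}g_{\beta,\mu}\in H.
\]
This sum has \(R\) terms. By the Leibniz rule, every local partial derivative of \(g_{\beta,\mu}\) of order at most \(k\) is divisible by \(\tau_i\sigma_jz_{\beta,\mu}\). Hence \(j^kg_{\beta,\mu}/z_{\beta,\mu}\) is a regular section of \(J^k(E\otimes A^d)\otimes A^{-s\delta}\), and it vanishes where \(\tau_i\sigma_j=0\). Let
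\[
u_{\beta,\mu}\in H^0(\G,\V\otimes A^{-s\delta})=H^0(\G,\W\otimes A^{b+2})
\]
be its image. For \(y\in\G\), let \(I(y)\) be the set of blocks \((i,j)\) such that \(\tau_i\sigma_j\) does not vanish at \(\pi(y)\). Then
\begin{equation}\label{eq:relation}
\sum_{\beta\in I(y)}\sum_{\mu=0}^{\delta}z_{\beta,\mu}\big(\pi(y)\big)\,u_{\beta,\mu}(y)=0\qquad\text{for all }y\in\J_{F_0}.
\end{equation}

\begin{lemm}\label{lemm:relations}
For a general choice of \(a=(a_{\beta,\mu})\), and for every \(y\in\J\), the space of linear relations among the vectors \(u_{\beta,\mu}(y)\), with \(\beta\in I(y)\) and \(0\leq\mu\leq\delta\), has dimension at most \(2m\).
\end{lemm}
\begin{proof}
Fix \(y\in\J\), and let \(R'\leq R\) be the number of these vectors. They form a matrix of size \(k\times R'\). Each column depends linearly on its own coefficient \(a_{\beta,\mu}\). For \(\beta\in I(y)\), the factor \((\tau_i\sigma_j)^{k+1}z_{\beta,\mu}\) is a unit at \(\pi(y)\). By~\eqref{eq:jets}, the linear map sending \(a\) to this matrix is therefore surjective.

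The set of matrices whose kernel has dimension at least \(2m+1\) is empty, or has codimension
\[
(2m+1)(k-R'+2m+1)\geq(2m+1)(R+1)>m(k+1)\geq\dim\J.
\]
The pairs \((y,a)\) for which the conclusion fails thus form a constructible set of dimension smaller than that of the space of coefficients. Its projection to that space is not dense.
\end{proof}

We fix such a choice of \(a\).

\subsection{Proof of the ampleness}
Let \(C\to\J_{F_0}\) be a morphism from a smooth connected projective curve. We pull back all bundles and sections to \(C\), and set \(h=\deg A\). We claim that
\begin{equation}\label{eq:nef}
\deg\W\geq\big((1-1/q)^2d-k^2-4k\big)h.
\end{equation}
If \(h=0\), this follows from Lemma~\ref{lemm:nef}. Assume \(h>0\).

Let \(I\) be the set of blocks \((i,j)\) such that \(\tau_i\sigma_j\not\equiv0\) on \(C\). The sections \(u_{\beta,\mu}\), for \(\beta\in I\), define a morphism
\[
u\colon\bigoplus_{\beta\in I}\O_C^{\delta+1}\longrightarrow\W\otimes A^{b+2}.
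\]
By Lemma~\ref{lemm:relations}, its kernel has rank at most \(2m\). Its image \(\I\) is locally free of rank at most \(R\). Since \(\W\) is nef, its subsheaves have degree at most \(\deg\W\). With~\eqref{eq:sizes}, this gives
\begin{equation}\label{eq:upper}
\deg\I\leq\deg\W+R(b+2)h\leq\deg\W+k^2h.
\end{equation}

To bound \(\deg\I\) from below, we first select a block. Choose \(i\) with \(\tau_i\not\equiv0\) on \(C\), and let \(D\) be the divisor of \(\tau_i\). Let \(D_j\leq D\) be the divisor of common zeros of \(\tau_i\) and \(\sigma_j\), with \(D_j=D\) if \(\sigma_j\equiv0\). At most \(n\) of the \(\sigma_j\) vanish at any point, so \(\sum_jD_j\leq nD\). Hence, for some \(j\),
\[
\deg D_j\leq nh/p=h/q.
\]
In particular \(\sigma_j\not\equiv0\), so that \(\beta=(i,j)\) lies in \(I\). The morphism
\[
\rho=[\tau_i^s:\sigma_j^s]\colon C\longrightarrow\P^1
\]
has degree at least \((1-1/q)sh\).

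The dual \(\I^\vee\) is the annihilator of \(\ker u\), a subbundle of corank at most \(2m\) of the dual trivial bundle. Let \(\K\) be its intersection with the summand \(\O_C^{\delta+1}\) indexed by \(\beta\). Then
\[
\operatorname{rank}\K\geq\delta+1-2m>(1-1/q)\delta.
\]
The quotient \(\I^\vee/\K\) embeds in the sum of the other summands, so it has degree at most zero. Thus \(\deg\I\geq-\deg\K\).

Identify the summand indexed by \(\beta\) with the trivial bundle of binary forms of degree \(\delta\). By~\eqref{eq:relation}, the vector formed by all the \(z_{\beta',\mu}\), \(\beta'\in I\), lies in \(\ker u\) at the generic point of \(C\). Therefore \(\K\) consists of forms vanishing at \(\rho\). The bundle of all such forms is isomorphic to \(\rho^*\O_{\P^1}(-1)^{\oplus\delta}\), by multiplication with the linear forms vanishing at \(\rho\). It follows that \(\deg\K\leq-\operatorname{rank}\K\cdot\deg\rho\), and hence
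\[
\deg\I\geq(1-1/q)^2s\delta\,h\geq\big((1-1/q)^2d-4k\big)h.
\]
Together with~\eqref{eq:upper}, this proves~\eqref{eq:nef}.

The class \(\det\W-((1-1/q)^2d-k^2-4k)A\) is therefore nef on \(\J_{F_0}\). It is also \(\pi\)-ample, so it becomes ample after adding a large multiple of \(A\). By convexity, it becomes ample after adding any positive multiple of \(A\). Since \(k^2>4k\), the class in Proposition~\ref{prop:ample} is ample on \(\J_{F_0}\).

Finally, the sets \(\J_F\) are the fibers of a projective morphism to \(H\). For a proper morphism, the locus of fibers on which a given line bundle is ample is Zariski open~\cite[Theorem~1.2.17]{Laz04}. No flatness is required. This proves Proposition~\ref{prop:ample}.\qed

\subsection{Lifting entire curves}\label{sse:lift}
We now prove Theorem~\ref{thm:strong}. Consider a germ \(\varphi\colon(\C,z)\to\P(E)\) whose projection \(f\) satisfies \(f'(z)\neq0\). Pulling back sections gives a surjection
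\[
J^k(E\otimes A^d)_{f(z)}\longrightarrow J^k(\varphi^*L)_z\cong\C^{k+1},
\]
which depends only on the \(k\)-jet of \(\varphi\). Dividing the target by a line gives a point of \(\G\). Let \(\J\) be the Zariski closure of the set of these points. Counting the parameters of the jet and of the line, we find
\[
\dim\J\leq(k+1)(n+e-1)+k<m(k+1).
\]
Let \(F\) satisfy the conclusion of Proposition~\ref{prop:ample} for this \(\J\).

Let \(\varphi\colon\C\to\P(E)\) be as in the theorem. Trivialize \(\varphi^*L\), choose a basis \((G_\alpha)\) of \(H\), and consider the entire functions \(v_\alpha=G_\alpha(\varphi)\) and \(v=F(\varphi)\). By~\eqref{eq:jets}, the \(k\)-fold exterior products of the \(G_\alpha\) generate \(\det\V\). Together with \(\pi\), they embed \(\G\) in the product of \(M\) and a projective space.

Assume first that \(v\not\equiv0\). Outside a discrete subset of \(\C\), divide \(J^k(\varphi^*L)_z\) by the line spanned by the jet of \(v\). This defines a map \(\psi\) to \(\J_F\), whose projective coordinates are the Wronskians
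\[
W_{\boldsymbol\alpha}=W(v,v_{\alpha_1},\dots,v_{\alpha_k}).
\]
After removing their common zeros, \(\psi\) extends holomorphically to \(\C\). We estimate its growth by Cartan's method. If \(W_{\boldsymbol\alpha}\not\equiv0\), then
\[
W_{\boldsymbol\alpha}=v\,v_{\alpha_1}\cdots v_{\alpha_k}\,
\det\left(\frac{(v_{\alpha_i}/v)^{(j)}}{v_{\alpha_i}/v}\right)_{1\leq i,j\leq k}.
\]
The quotients \(v_\alpha/v\) have characteristic at most \(T_{\varphi,L}+O(1)\). Hence~\eqref{eq:LLD} and Jensen's formula give
\[
\big\langle\log\max_{\boldsymbol\alpha}|W_{\boldsymbol\alpha}|\big\rangle_r\leq N(r,v)+\big(k+o(1)\big)T_{\varphi,L}.
\]
At a zero of \(v\) of order \(\nu>k\), every \(W_{\boldsymbol\alpha}\) vanishes to order at least \(\nu-k\). Subtracting the counting function of the common zeros, we obtain
\begin{equation}\label{eq:cartan}
T_{\psi,\det\V}\leq N^{[k]}(r,v)+\big(k+o(1)\big)T_{\varphi,L}.
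\end{equation}

If \(v\equiv0\), use instead the quotient \(J^k(\varphi^*L)_z\to J^{k-1}(\varphi^*L)_z\). This again defines \(\psi\colon\C\to\J_F\), now with coordinates \(W(v_{\alpha_1},\dots,v_{\alpha_k})\). Factor them in the same way, with \(v_{\alpha_1}\) in the role of \(v\). One gets~\eqref{eq:cartan} without the counting term.

In both cases \(T_{\varphi,L}=T_\varphi+dT_f+O(1)\) and \(\det\W=\det\V\otimes A^{k(2k-d)}\). Therefore
\[
T_{\psi,\det\W}\leq N^{[k]}(r,v)+kT_\varphi+2k^2T_f+o(T_f+T_\varphi),
\]
with the same convention on the counting term. On the other hand, Proposition~\ref{prop:ample} gives
\[
T_{\psi,\det\W}\geq\big((1-1/q)^2d-2k^2\big)T_f-O(1).
\]
Comparing the last two inequalities proves Theorem~\ref{thm:strong}.\qed

\subsection{Application to differential equations}
We need a standard consequence of~\eqref{eq:LLD}. If \(Q\) is a holomorphic jet differential on \(M\) with values in a Hermitian line bundle, then every entire curve \(f\) satisfies
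\begin{equation}\label{eq:jetLLD}
\big\langle\log^+\|Q(f)\|\big\rangle_r=o(T_f).
\end{equation}
Indeed, cover \(M\) by finitely many compact sets, near each of which some rational functions \(x_1,\dots,x_n\) are coordinates and do not vanish. Where \(f\) lies in such a set, \(\|Q(f)\|\) is bounded by a polynomial in the \(|(x_i\circ f)^{(j)}/(x_i\circ f)|\).

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
Apply Theorem~\ref{thm:strong} to \(E=E_{\ell,w}\otimes A^t\), with \(d-t\) in place of \(d\) and with \(F=P\). The assumption \(c>0\) implies \(d-t\geq5k\).

Let \(f\) be an entire curve, and let \((Q_\alpha)\) be a basis of \(H^0(M,E)\). Evaluation on the jets of \(f\) is a morphism \(f^*E\to f^*A^t\), which is surjective where \(f'\neq0\). It defines a holomorphic lift \(\varphi=(f,[Q_\alpha(f)]_\alpha)\colon\C\to\P(E)\). By~\eqref{eq:jetLLD},
\[
T_\varphi\leq\big(t+o(1)\big)T_f.
\]
In trivializations, \(P(f)\) is the product of \(F(\varphi)\) and a greatest common divisor of the \(Q_\alpha(f)\). If \(P(f)\equiv0\), Theorem~\ref{thm:strong} gives \(cT_f\leq o(T_f)\), which is impossible. So \(P(f)\not\equiv0\), and the same theorem gives
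\[
\big(c-o(1)\big)T_f\leq N^{[k]}\big(r,F(\varphi)\big)\leq N^{[k]}\big(r,P(f)\big).\qedhere
\]
\end{proof}

\begin{coro}\label{coro:field}
If \(n\geq2\) and \(d\) is large enough, no entire curve is tangent to a general section of \(T_M\otimes A^d\).
\end{coro}
\begin{proof}
Choose \(t\) such that \(E=T_M\otimes A^t\) is globally generated. Let \(F\in H^0(M,E\otimes A^{d-t})\) be general, and suppose that \(f\) is an entire curve with \(f'\wedge F(f)\equiv0\). Since \(\Omega^2_M\otimes A^3\) is globally generated, it has a section \(\eta\) with \(\eta(f',\cdot)\not\equiv0\). The morphism \(\eta(f',\cdot)\colon f^*E\to f^*A^{t+3}\) defines a lift \(\varphi\) with \(F(\varphi)\equiv0\). By~\eqref{eq:jetLLD}, \(T_\varphi\leq(t+3+o(1))T_f\). This contradicts Theorem~\ref{thm:strong}, with \(q=2\), as soon as \(d-t>16k^2+4k(t+3)\).
\end{proof}

\subsection{Remarks on the degrees}\label{sse:degrees}
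For \(q=2\), the condition \(c>0\) in Theorem~\ref{thm:ode} reads
\[
d>16k^2+(4k+1)t,\qquad\text{where }k=4n(n+1)(4n+4e+1).
\]
For Pfaff equations one can take \(e=n\) and \(t=2\). Some growth in \(n\) is necessary. A section of \(\Omega_{\P^n}(d)\), with \(d\geq2\), defines a section of an ample bundle of rank \(d-1\) on the Grassmannian of lines. It therefore has an integral line whenever \(d\leq2n-1\).

Proposition~\ref{prop:ample} also bounds the degrees of algebraic solutions. Let \(f\colon C\to M\) be a nonconstant solution of a general Pfaff equation, where \(C\) is smooth projective of genus \(g\). In the notation of Sect.~\ref{sse:lift}, the bundle \(\psi^*\V\) is a subsheaf of full rank of \(J^{k-1}(\varphi^*L)\). Its degree is thus at most \(k\deg\varphi^*L+k(k-1)(g-1)\). Moreover \(\deg\varphi^*\O(1)\leq2g-2+2\deg f^*A\). With \(c\) and \(k\) as in Theorem~\ref{thm:ode}, it follows that
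\[
c\,\deg f^*A\leq k(k+1)(g-1).
\]

\section{On foliations of projective space}

In this section we prove Theorem~\ref{thm:fol}. We show that a tangent curve rarely passes through the singular points, by using hypersurfaces that have high contact with the separatrices. This use of a nonalgebraic formal curve is familiar from algebraicity criteria~\cite{Bos01}. The last step is a form of McQuillan's refined tautological inequality~\cite{McQ98}.

We need the following part of the theorem of Lins Neto and Soares~\cite{LS96}. For \(n,d\geq2\), there is a section \(v_0\) of \(T_{\P^n}(d-1)\) such that:
\begin{itemize}
\item \(v_0\) has \(\nu=1+d+\dots+d^n\) zeros, all nondegenerate;
\item at each zero the eigenvalues are distinct, and no ratio of two of them is a positive real number;
\item \(v_0\) has no invariant algebraic curve.
\end{itemize}
We fix an integer \(K\geq\nu(n+1)/\varepsilon\), and set \(j=2K\).

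\subsection{The open set}
Let \(o\) be a nondegenerate zero of a vector field \(v\). Let \(\lambda\) be a simple eigenvalue at \(o\), such that \(2\lambda,\dots,B\lambda\) are not eigenvalues. Choose affine coordinates \((x,y)\in\C\times\C^{n-1}\) centered at \(o\), in which the linear part of \(v\) is \((x,y)\mapsto(\lambda x,\Lambda y)\). There is a unique substitution \(y\mapsto y-\sum_{i=2}^Bc_ix^i\) after which
\begin{equation}\label{eq:normal}
v(y)=\Lambda y+O\big(|y|(|x|+|y|)\big)+O\big(|x|^{B+1}\big).
\end{equation}
Indeed, the \(c_i\) are determined successively by linear equations whose matrices \(i\lambda-\Lambda\) are invertible. In the new coordinates, let \(\Gamma_{o,\lambda}\) be the subscheme \((y=0,\ x^B=0)\). It depends algebraically on \((v,o,\lambda)\).

For \(v_0\), the construction works for every \(B\), and gives invariant formal curves. The Zariski closure of such a curve is irreducible and invariant, so it has dimension at least two. Hence the restrictions of the forms of degree \(j\) to the formal curve span a space of dimension at least \(\binom{j+2}{2}>Kj\). We can therefore fix \(B\) so large that \(v_0\) belongs to the set \(U\) of sections \(v\) satisfying the following two conditions.
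\begin{enumerate}
\item The section \(v\) has exactly \(\nu\) zeros, all nondegenerate. At each of them the eigenvalues are distinct, and no ratio of two of them is a quotient of positive integers at most \(KB\).
\item For each zero \(o\) and each eigenvalue \(\lambda\) at \(o\), the restriction map from \(H^0(\P^n,\O(j))\) to \(\Gamma_{o,\lambda}\) has rank greater than \(Kj\).
\end{enumerate}
Condition (1) defines a Zariski open set, over which the triples \((v,o,\lambda)\) form a finite \'etale cover. The rank condition fails on a closed subset of this cover, whose image is closed. Thus \(U\) is a nonempty Zariski open set.

We fix \(v\in U\). By (2), the forms of degree \(j\) attain more than \(Kj\) distinct vanishing orders on \(\Gamma_{o,\lambda}\). So for each pair \((o,\lambda)\) there is a form \(P_{o,\lambda}\) of degree \(j\) such that, in the coordinates of~\eqref{eq:normal},
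\begin{equation}\label{eq:contact}
Kj\leq\ord_xP_{o,\lambda}(x,0)<B.
\end{equation}

\subsection{Tangent curves near a zero}

\begin{lemm}\label{lemm:branch}
Let \(\gamma\colon(\C,0)\to(\P^n,o)\) be a nonconstant germ tangent to \(v\), where \(v(o)=0\). Write \(\gamma'=\theta\,v(\gamma)\), and let \(\mu\) be the vanishing order of \(\gamma\). Then \(\theta\) has a simple pole. If \(\mu<K\), there is an eigenvalue \(\lambda\) such that
\[
Kj\leq\ord_0(P_{o,\lambda}\circ\gamma)<\infty.
\]
\end{lemm}
\begin{proof}
The linear part of \(v\) is invertible, so \(v(\gamma)\) vanishes to order \(\mu\), while \(\gamma'\) vanishes to order \(\mu-1\). Hence \(\theta\) has a simple pole, say with residue \(\kappa\). Comparing leading terms shows that the leading coefficient of \(\gamma\) is an eigenvector, with eigenvalue \(\lambda=\mu/\kappa\).

In the coordinates of~\eqref{eq:normal} attached to \(\lambda\), the function \(x\circ\gamma\) has order \(\mu\), and \(y\circ\gamma\) has order \(a>\mu\), possibly infinite. Assume that \(\mu<K\), and suppose that \(a<\mu B\). Let \(y_a\neq0\) be the leading coefficient of \(y\circ\gamma\). By~\eqref{eq:normal}, the terms of order \(a-1\) in the equation \((y\circ\gamma)'=\theta\cdot v(y)\circ\gamma\) give \(ay_a=\kappa\Lambda y_a\). So \(\lambda a/\mu\) is an eigenvalue of \(\Lambda\), which contradicts condition (1).

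Thus \(a\geq\mu B\). By~\eqref{eq:contact}, the order of \(P_{o,\lambda}\circ\gamma\) is then exactly \(\mu\cdot\ord_xP_{o,\lambda}(x,0)\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fol}}
Let \(f\) be either a tangent entire curve or the normalization of an invariant algebraic curve \(C\). Write \(f'=\theta\,v(f)\), where \(\theta\) is a nonzero meromorphic one-form with values in \(f^*\O(1-d)\). By Lemma~\ref{lemm:branch}, its poles are simple, and they are the points lying over the zeros of \(v\).

We sort the points over a zero \(o\) into \(n+1\) classes. The first class consists of those with \(\mu\geq K\). They are zeros of order at least \(K\) of a linear form that vanishes at \(o\) and not identically along \(f\). The other points are sorted by the eigenvalue \(\lambda\) given by the lemma. If the class of \(\lambda\) is not empty, then \(P_{o,\lambda}\circ f\not\equiv0\), and each point of the class is a zero of order at least \(Kj\) of this form of degree \(j\).

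In the algebraic case, each class has at most \(\deg C/K\) points, by B\'ezout's theorem. Hence \(\theta\) has at most \(\nu(n+1)\deg C/K\leq\varepsilon\deg C\) poles. Taking the degree of its divisor gives
\[
2g-2-(d-1)\deg C\geq-\varepsilon\deg C.
\]

For an entire curve, the first main theorem shows in the same way that the counting function of the poles of \(\theta\) is at most \(\varepsilon T_f+O(1)\). The Poincar\'e--Lelong formula then gives
\begin{equation}\label{eq:final}
(d-1)T_f\leq\varepsilon T_f+\big\langle\log^+\|\theta\|\big\rangle_r+O(1).
\end{equation}
Since the zeros of \(v\) are nondegenerate, \(\P^n\) is covered by finitely many compact sets, each contained in an affine chart with coordinates \(x_1,\dots,x_n\) such that \(\max_i|x_i|=O(\|v\|)\) on that set. Where \(f\) lies in such a set,
\[
\|\theta\|=\frac{\|f'\|}{\|v(f)\|}=O\Big(\sum_i\Big|\frac{(x_i\circ f)'}{x_i\circ f}\Big|\Big),
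\]
the sum being over the indices with \(x_i\circ f\not\equiv0\). By~\eqref{eq:LLD}, the mean in~\eqref{eq:final} is \(o(T_f)\). This is impossible, because \(\varepsilon<1\leq d-1\).\qed

\end{document}
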